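\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\sH}{\mathscr H}
\newcommand{\sL}{\mathscr L}
\newcommand{\sV}{\mathscr V}
\newcommand{\sW}{\mathscr W}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\coH}{\mathrm H}
\newcommand{\de}{\mathrm d}
\newcommand{\tm}{\mathsf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\SU}{SU}
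\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\title[Non-self-dual cusp forms of nonzero weight]
{Non-Self-Dual Cusp Forms of Nonzero Weight from Quartic Twisted Moments of Elliptic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $n=3,4,5$, we prove that there is a cohomological cusp form on $\GL_n$ over a totally real field whose Galois representations have Zariski dense image and whose weight is not a twist of the trivial one. The Hodge--Tate weights are $\{0,2,4\}$, $\{0,1,3,4\}$ and $\{0,1,3,5,6\}$. The forms come from explicit motives over $\QQ(\sqrt3)$, attached to symmetric power moments of a pencil of elliptic curves twisted by a quartic character.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The moments}
Put $F=\QQ(\sqrt3)$ and $R=\ZZ[\sqrt3,1/6]$. Let $\FF_q$ be a finite field over $R$, so that $q\equiv\pm1\bmod 12$, and let $\phi$ be its quadratic character. For $t\in\FF_q$ with $t^3\ne1$, the elliptic curve
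\begin{equation}\label{eq:E}
E_t\colon\ y^2=x^3-3t(t^3-1)x+2(t^3-1)^2
\end{equation}
has discriminant $12^3(t^3-1)^3$ and $j$-invariant $1728t^3$. Substituting $x=(t^3-1)z$, we find that its Frobenius trace is
\begin{equation}\label{eq:a}
a_t=-\sum_{z\in\FF_q}\phi\big((t^3-1)z^3-3tz+2\big).
\end{equation}

Choose $\theta\in\ol\FF_q$ with $\theta^2=-1$ and put $\omega=(-1+\theta\sqrt3)/2$. Let $q^*=\pm q$ be congruent to $1$ modulo $4$. Define $\chi(t)\in\{\pm1,\pm i\}$ by
\[
\chi(t)=i^m\quad\text{if}\quad
\Big(\frac{t-\omega}{t-\omega^2}\Big)^{(q^*-1)/4}=\theta^m .
\]
This is independent of the choice of $\theta$. Throughout the paper, a positive integer $n$ is written as
\[ n=k+e,\qquad k\text{ odd},\quad e\in\{0,1\}. \]
Let $S_k(a)=\sum_{m=0}^k\alpha^m\beta^{k-m}$, where $\alpha+\beta=a$ and $\alpha\beta=q$. Thus
\[ S_1(a)=a,\qquad S_3(a)=a(a^2-2q),\qquad S_5(a)=a(a^2-q)(a^2-3q). \]
The \textit{quartic twisted moments} of the pencil are the Gaussian integers
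\[
\tm_n(q)=\sum_{t\in\FF_q,\ t^3\neq1}\chi(t)\,\phi(t-1)^e\,S_k(a_t).
\]
For example, over $\FF_{11}$ with $\sqrt3=6$, we have $\tm_1(11)=-12$ and $\tm_3(11)=-6-108i$. We use these sums to answer an existence question for automorphic forms.

\subsubsection*{Non-self-dual cusp forms}
Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n$ over a totally real field. Its weight $\mu=(\mu_1\ge\dots\ge\mu_n)$ at each real place specifies the coefficient system to whose cohomology $\pi$ contributes. By \cite{HLTT,Scholze}, it has Galois representations $r_\iota(\pi)$, indexed by the isomorphisms $\iota\colon\ol\QQ_\ell\to\CC$. We say that $\pi$ has \textit{full monodromy} if their images are Zariski dense in $\GL_n$. For $n\ge3$, this excludes the essentially self-dual forms. It also excludes automorphic inductions and tensor products, such as the non-self-dual forms on $\GL_6$ of Ramakrishnan and Wang \cite{RW}.

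Forms with full monodromy are hard to find when $n\geq3$. Ash, Grayson and Green \cite{AGG} discovered non-self-dual cusp forms on $\GL_3$ by computation; see \cite{Porat} for recent data. Van Geemen and Top \cite{GT} constructed non-self-dual motives of rank three from surfaces with an automorphism of order four, and Ito, Koshikawa and Mieda \cite{IKM} proved that one of them is automorphic. Over CM fields, Qian \cite{Qian} works with non-self-dual pieces of the Dwork family in higher rank. All of these examples have weight zero up to twist, which means that their Hodge--Tate weights are consecutive.

\subsubsection*{Nonzero weights}
With nontrivial coefficients, Ash and Pollack \cite{AP} found only symmetric squares in the cuspidal cohomology of $\SL_3(\ZZ)$, and they conjecture that nothing else occurs in level one. For congruence subgroups of $\SL_4(\ZZ)$, Ash, Gunnells and McConnell \cite{AGM} report no irreducible non-self-dual Galois representation even in weight zero. One is led to the following problem.

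\begin{quote}
\textit{For $n\ge3$, is there a cohomological cusp form on $\GL_n$ over a totally real field with full monodromy, whose weight is not a twist of zero?}
\end{quote}

To our knowledge, no example has been given for any $n\ge3$. The two usual sources of motives do not supply one. Galois representations in the cohomology of Shimura varieties are expected to satisfy a self-duality condition (see the introduction of \cite{IKM}). In a family of motives, a gap in the Hodge numbers makes a step of the Hodge filtration flat, by Griffiths transversality. So a family with irreducible monodromy has no gap.

Isolated motives with gaps do arise from symmetric power moments. For Kloosterman sums, Fres\'an, Sabbah and Yu \cite{FSY}, and Lim, Tu and Yu \cite{LTY} in the quadratic twisted case, cut the motive out as an isotypic part on a Kummer cover, find Hodge numbers at most one, and deduce potential automorphy. Their motives are self-dual. We use the same three steps with a twist that destroys self-duality. The automorphy theorem then available requires an ordinary prime with large residual image, and much of the work lies in producing one.

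\subsection{Main results}
We write $G_L$ for the absolute Galois group of a field $L$. Frobenius elements are geometric, and the cyclotomic character $\eps$ has Hodge--Tate weight $-1$. The weights that occur are as follows.
\begin{equation}\label{eq:weights}
\begin{array}{c|c|c}
n&\text{Hodge--Tate weights}&\mu\\\hline
3&0,2,4&(2,1,0)\\
4&0,1,3,4&(1,1,0,0)\\
5&0,1,3,5,6&(2,2,1,0,0)
\end{array}
\end{equation}

\begin{thm}\label{thm:GR}
Let $n\in\{3,4,5\}$. The moments $\tm_n(q)$ determine, through the trace formula \eqref{eq:trace}, a compatible system
\[ \rho_{n,\lambda}\colon G_F\longrightarrow\GL_n(\QQ(i)_\lambda), \]
where $\lambda\mid\ell$ runs over the primes of $\QQ(i)$. Each $\rho_{n,\lambda}$ is unramified outside $6\ell$, pure of weight $k+1$, and de Rham with the Hodge--Tate weights \eqref{eq:weights} at every embedding of $F$. Its image is Zariski dense in $\GL_n$.
\end{thm}

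\begin{thm}\label{thm:AF}
Let $n\in\{3,4,5\}$. There are a finite totally real Galois extension $F'/F$ and a regular algebraic cuspidal automorphic representation $\pi$ of $\GL_n(\mathbb A_{F'})$ whose Galois representations are the $\rho_{n,\lambda}|_{G_{F'}}$. The form $\pi$ has full monodromy, and has the weight $\mu$ of \eqref{eq:weights} at every real place.
\end{thm}

This answers the problem affirmatively for $n=3,4,5$. For $n=3$, the coefficient system is a twist of the adjoint representation at each real place, so its highest weight is regular. The field $F'$ is not explicit, and we do not obtain an example over $\QQ$. For $n\ge6$, our motives have a Hodge number greater than one and give no cohomological form.

\medskip
In \S\ref{sect:coh}, we express the moments as Frobenius traces and evaluate them at primes above $11$ and $13$. In \S\ref{sect:gal}, we compute the Hodge numbers. We then use one of the two primes as the ordinary prime and the other to control the residual image, and apply Qian's potential automorphy theorem. The only numerical input is a list of point counts over fields with at most $169$ elements, given in Appendix \ref{sect:tables}.

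\section{Cohomology of the twisted symmetric powers}\label{sect:coh}

\subsection{The sheaves}
Let $U=\operatorname{Spec}R[t,(t^3-1)^{-1}]$, with inclusion $j\colon U\to\PP^1_R$. Fix a prime $\lambda\mid\ell$ of $\QQ(i)$ and invert $\ell$ on the base. All sheaves have coefficients in $\QQ(i)_\lambda$. Let $\sV$ be the lisse sheaf on $U$ with fibres $\coH^1(E_t)$.

Let $T$ be the torus over $R$ whose points are the expressions $a+b\theta$ with $a^2+b^2=1$, where $\theta$ is a formal square root of $-1$. The fourth power map on $T$ is a Galois cover with the \emph{constant} group $\{\pm1,\pm\theta\}$. This is what allows a quartic twist over a real field. Pull the cover back along
\[
f\colon U\longrightarrow T,\qquad
f(t)=\frac{2t+1-\theta\sqrt3}{2t+1+\theta\sqrt3}=\frac{t-\omega}{t-\omega^2}.
\]
The Frobenius endomorphism of $T$ over $\FF_q$ is the $q^*$-th power map. Hence one of the two faithful characters of the covering group defines a lisse sheaf $\sL$ of rank one on $U$ with trace function $\chi$. Let $\sL_\phi$ be the quadratic Kummer sheaf of $t-1$, and set
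\[
\sW_n=\Sym^k\sV\otimes\sL\otimes\sL_\phi^{\otimes e},\qquad
M_{n,\lambda}=\coH^1(\PP^1_{\ol F},j_*\sW_n).
\]
We denote by $\rho_{n,\lambda}$ the action of $G_F$ on $M_{n,\lambda}$, and normalize it as
\[ r_{n,\lambda}=\rho_{n,\lambda}\otimes\eps^{(k+1)/2}. \]

The complement of $U$ is \'etale over $R$, and $\sW_n$ is tame along it. So $\rho_{n,\lambda}$ is unramified outside $6\ell$, and $M_{n,\lambda}$ can be computed on the fibres over finite fields. It is pure of weight $k+1$ by \cite{WeilII}.

The nontrivial automorphism $\sigma$ of $F$ replaces $f$ by $f^{-1}$, and hence $\sL$ by its dual. It does not change $\sV$ or $\sL_\phi$. Poincar\'e duality therefore gives
\begin{equation}\label{eq:sigma}
r_{n,\lambda}^{\,\sigma}\simeq r_{n,\lambda}^\vee .
\end{equation}

\subsection{Local monodromy}
Suppose for the moment that $q\equiv1\bmod12$. Put $\delta=\theta\sqrt3=\omega-\omega^2\in\FF_q$. Let $\kappa$ be the quartic character of $\FF_q^\times$ with $\kappa(c)=i^m$ when $c^{(q-1)/4}=\theta^m$. Let $b(D)$ be the Frobenius trace of $y^2=x^3-Dx$, and define
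\[
B_n(q)=\frac{\phi(\omega-1)^e}{q-1}\sum_{c\in\FF_q^\times}\kappa(c)
\Big(S_k\big(b(\delta c)\big)+S_k\big(b(-\delta/c)\big)\Big).
\]
For $q\equiv-1\bmod12$, put $B_n(q)=0$.

\begin{lem}\label{lem:local}
Over $\FF_q$, the inertia invariants of $\sW_n$ are as follows.
\begin{enumerate}
\item At $t=1$, they vanish.
\item At $t=\infty$, they have dimension $1-e$, and Frobenius acts trivially on them.
\item At each of $\omega$ and $\omega^2$, they have dimension $(k+1)/2$. If $q\equiv1\bmod12$, the two Frobenius traces add up to $B_n(q)$.
\end{enumerate}
Moreover, if $q\equiv1\bmod12$ and $\sqrt3$ is a square in $\FF_q$, then
\begin{equation}\label{eq:B}
B_n(q)=\phi(\omega-1)^e\,\ol\kappa(\delta)\,S_k\big(b(1)\big).
\end{equation}
\end{lem}

\begin{proof}
The fibres of \eqref{eq:E} at $t^3=1$ have Kodaira type III. A generator of tame inertia thus acts on $\Sym^k\sV$ with eigenvalues $i$ and $-i$, each of multiplicity $(k+1)/2$. It acts on $\sL\otimes\sL_\phi^{\otimes e}$ by $\pm1$ at $t=1$, and by $\pm i$ at $\omega$ and $\omega^2$. This gives (1) and the dimensions in (3).

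The fibre at infinity is $y^2=(x-1)^2(x+2)$, of type $\mathrm I_3$. It is split because $3$ is a square. Since $f(\infty)=1$ and $\sL_\phi$ ramifies at infinity, we get (2).

At $\omega$, inertia acts through $\mu_4$, and the trace on the invariants is the average of the traces of the four lifts of Frobenius. These lifts are the Frobenius elements of the extensions $\FF_q((s))$ defined by $f(t)=cs^4$, for $c\in\FF_q^\times$ modulo fourth powers. Over such an extension, $\sL$ is unramified with trace $\kappa(c)$. The coefficient of $x$ in \eqref{eq:E} has leading term $-9\delta cs^4=-\delta c(\delta s)^4$, and the constant coefficient has order $8$. So $E_t$ has good reduction $y^2=x^3-\delta cx$.

At $\omega^2$, the substitution $f(t)=cs^{-4}$ gives $y^2=x^3+\delta c^{-1}x$ in the same way. As $\phi(\omega^2-1)=\phi(\omega-1)$, this proves (3).

If $\sqrt3$ is a square, then $\kappa(-\delta^2)=\kappa(3)=1$. The sum in $B_n(q)$ then equals
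\[ \ol\kappa(\delta)\sum_{D\in\FF_q^\times}\big(\kappa(D)+\ol\kappa(D)\big)S_k\big(b(D)\big). \]
Only squares $D$ contribute, and for them $b(D)=\kappa(D)b(1)$. Since $S_k$ is odd, \eqref{eq:B} follows.
\end{proof}

\subsection{The traces}
The pencil is not isotrivial, so $\sW_n$ is geometrically irreducible and $j_*\sW_n$ has cohomology only in degree one. By Lemma \ref{lem:local}, the Euler characteristic formula gives
\[ \dim M_{n,\lambda}=2(k+1)-(k+1)-(1-e)=n, \]
and the Lefschetz formula gives
\begin{equation}\label{eq:trace}
\tau_n(q):=\tr(\Frob_q\mid M_{n,\lambda})=-\tm_n(q)-B_n(q)-(1-e).
\end{equation}
In particular, the characteristic polynomial
\[ P_{n,v}(X)=X^n-c_1X^{n-1}+c_2X^{n-2}-\dots+(-1)^nc_n \]
of $\Frob_v$ at a prime $v\nmid6\ell$ has coefficients in $\QQ(i)$ and is independent of $\lambda$. If $v$ has norm $q$, purity implies
\begin{equation}\label{eq:fe}
c_{n-m}=c_n\,\ol c_m\,q^{-m(k+1)} .
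\end{equation}

We shall use the two primes
\[ \fp=(11,\sqrt3-6)=(4+3\sqrt3),\qquad \fq=(13,\sqrt3-9). \]
Their traces over $\FF_p$ and $\FF_{p^2}$, where $p$ is the norm, are evaluated in Appendix \ref{sect:tables}. Since $c_1=\tau_n(p)$ and $2c_2=\tau_n(p)^2-\tau_n(p^2)$, we obtain the following.

\begin{prop}\label{prop:table}
At both $\fp$ and $\fq$, one has $\tau_1(p)=p$. For $n=3,4,5$, the coefficients $c_1,c_2$ are
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|cc|cc}
n&c_1\text{ at }\fp&c_2\text{ at }\fp&c_1\text{ at }\fq&c_2\text{ at }\fq\\\hline
3&5+108i&11^2(5-108i)&3-162i&13^2(3+162i)\\
4&-162+84i&11\cdot1390&-116+162i&-13\cdot1074\\
5&737-1692i&11(28556-10332i)&-895+1134i&-13(169238+169938i)
\end{array}
\]
\end{prop}

\subsubsection*{The determinant}
By \eqref{eq:fe}, the table gives $c_3=p^6$ for $n=3$, and $c_4=p^8$ for $n=4$. For $n=5$, we need a congruence.

\begin{lem}\label{lem:det}
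For $n=5$, one has $c_5\equiv p\bmod 3$ at both $\fp$ and $\fq$.
\end{lem}

\begin{proof}
Take $\lambda=(3)$. The discriminant of \eqref{eq:E} is a cube, so the monodromy of the reduction $\ol\sV$ lies in a Sylow $2$-subgroup of $\GL_2(\FF_3)$. An element of this subgroup has eigenvalues $\pm(1,1)$, $(1,-1)$, $(i,-i)$ or $(\zeta,\zeta^3)$, with $\zeta$ of order $8$. Comparing eigenvalues in each case shows that
\[ \Sym^5\ol\sV\simeq\ol\sV\oplus\ol\sV(-1)^{\oplus2}. \]
At the points $t^3=1$, inertia acts through a group of order prime to $3$, so taking invariants commutes with reduction. Let $Z_n(Y)$ be the $L$-function of $j_*\sW_n$ on the affine line over $\FF_p$. Comparing Euler factors, we get
\[ Z_5(Y)\equiv Z_1(Y)Z_1(pY)^2\bmod3. \]
For odd $n$, Lemma \ref{lem:local}(2) gives $Z_n(Y)=(1-Y)\det(1-\Frob_pY\mid M_{n,\lambda})$. Thus $Z_1(Y)=(1-Y)(1-pY)$, and the coefficients of $Y^6$ give $c_5\equiv p^7\equiv p\bmod 3$.
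\end{proof}

\section{Galois representations and cusp forms}\label{sect:gal}

\subsection{The motives}
Let $K=F(\sqrt{-1})=\QQ(\zeta_{12})$, and regard $\theta$ and $\omega$ as elements of $K$. Let $C$ be the smooth projective curve over $\mathcal O_K[1/6]$ with affine equations
\[ y_1^4=t-1,\qquad y_2^4=t-\omega,\qquad y_3^4=t-\omega^2. \]
It is a Galois cover of $\PP^1$ with group $\mu_4^3$, and has ramification index $4$ along the reduced divisor $D$ above infinity. Put $u=y_1y_2y_3$. Replacing $(x,y)$ by $(u^2x,u^3y)$ shows that the pencil has good reduction on $C\setminus D$. Along $D$ it has type $\mathrm I_{12}$. As a representation of $G_K$, the space $M_{n,\lambda}$ is the isotypic part of $\coH^1(C_{\ol K},j_*\Sym^k\sV)$ for one of the characters
\[ \vartheta^{\pm1},\qquad \vartheta(\zeta_1,\zeta_2,\zeta_3)=\zeta_1^{2e}\zeta_2\zeta_3^{-1}. \]

Adding a full level $12$ structure gives a finite \'etale cover $C'\to C$. The classifying map from $C'$ to the modular curve $X(12)$ is \'etale at the cusps. Hence the pullback to $C'$ of Deligne's desingularized Kuga--Sato variety \cite{Deligne} is smooth and projective over $\mathcal O_K[1/6]$. Scholl's computation \cite[Thm.\,1.2.1]{Scholl} depends only on the structure at the cusps, and applies to this pullback. His projector, followed by an idempotent of $\mu_4^3\times\GL_2(\ZZ/12)$, cuts out a motive over $K$ with coefficients in $\QQ(i)$ and realizations $M_{n,\lambda}$.

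The comparison theorems now show that $\rho_{n,\lambda}$ is de Rham, with Hodge--Tate weights given by the Hodge numbers of this motive. For $\ell>3$, it is crystalline at the places of $K$ above $\ell$. By \cite{KM}, the crystalline Frobenius at such a place has the same characteristic polynomial as Frobenius on the realizations prime to $\ell$.

\subsubsection*{The de Rham realization}

\begin{prop}\label{prop:Hodge}
For either character $\vartheta^{\pm1}$, the Hodge numbers are
\[ h^{k+1,0}=h^{0,k+1}=\Big\lfloor\frac{n+2}{4}\Big\rfloor \]
and, for $1\le m\le k$,
\[
h^{m,k+1-m}=\begin{cases}1,& m\equiv\frac{k+1}2+e\bmod2,\\0,&\text{otherwise}.\end{cases}
\]
In particular, for $n=3,4,5$, the Hodge--Tate weights are those in \eqref{eq:weights}.
\end{prop}

\begin{proof}
We work over $\CC$. Let $\sH$ be the Hodge line bundle of the semistable family over $C$, and let $Z$ be the divisor of zeros of the Kodaira--Spencer map $\sH^{2}\to\Omega_C^1(D)$. The $j$-invariant is $1728t^3$. So the map from $C\setminus D$ to the moduli stack of elliptic curves is \'etale where $u\ne0$, and has ramification index two where $u=0$. Thus $Z$ is the reduced divisor $u=0$.

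By Zucker's theorem \cite{Zucker}, the graded pieces of the Hodge filtration are computed by the graded logarithmic de Rham complex. Its differentials are nonzero multiples of the Kodaira--Spencer map. For the cohomology of $j_*\Sym^k\sV$ this gives
\begin{gather*}
\coH^{k+1,0}=\coH^0(C,\sH^k\otimes\Omega^1_C),\qquad
\coH^{0,k+1}=\coH^1(C,\sH^{-k}),\\
\coH^{m,k+1-m}=\coH^0\big(Z,(\sH^{2m-k-2}\otimes\Omega^1_C)|_Z\big)
\quad(1\le m\le k).
\end{gather*}
On $C\setminus D$, the bundles $\sH$ and $\Omega_C^1$ are generated by $\xi=u\,\de x/y$ and $\nu=\de t/u^3$, where $x,y$ are the coordinates in \eqref{eq:E}. Along $D$, the bundle $\sH$ is generated by $t\,\de x/y$, while $t$ and $u$ have poles of orders $4$ and $3$. So $\xi$ and $\nu$ vanish along $D$ to orders $1$ and $4$.

The divisor $Z$ consists of three orbits, whose stabilizers are the three factors of $\mu_4^3$. Each stabilizer acts on $\xi^{2m-k-2}\nu$ by the character $\zeta^{2m-k-1}$, which has even exponent. The restriction of $\vartheta^{\pm1}$ to the second or third factor has odd exponent, so these two orbits contribute nothing. The first orbit contributes one dimension exactly when $2m-k-1\equiv2e\bmod4$. This proves the second formula.

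The $\vartheta^{\pm1}$-part of $\coH^{k+1,0}$ consists of the sections
\[ g(t)\,y_1^{a}y_2^{b}y_3^{c}\,\xi^k\nu,\qquad 4\deg g+a+b+c\le k+4, \]
where $g$ is a polynomial and $0\le a,b,c\le3$ are determined by
\[ (a,b,c)+(k-3)(1,1,1)\equiv(2e,\pm1,\mp1)\bmod4 . \]
Here $\{b,c\}=\{1,3\}$ and $a\in\{0,2\}$. The dimension is therefore $\lfloor(k-a)/4\rfloor+1=\lfloor(n+2)/4\rfloor$. Serre duality gives the same value for $h^{0,k+1}$.
\end{proof}

\subsubsection*{The \'etale realization}
From now on, $n\in\{3,4,5\}$. By Proposition \ref{prop:Hodge}, the character $\det r_{n,\lambda}$ has Hodge--Tate weight zero, and hence finite order. Its values on Frobenius elements lie in $\QQ(i)$, so it takes values in $\mu_4$. This group injects into $\ZZ[i]/3$. Together with Lemma \ref{lem:det} and the sentence preceding it, this shows that
\begin{equation}\label{eq:det}
(\det r_{n,\lambda})^4=1,\qquad c_n=p^{n(k+1)/2}\ \text{ at $\fp$ and $\fq$}.
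\end{equation}
The polynomials $P_{n,\fp}$ and $P_{n,\fq}$ are now determined by Proposition \ref{prop:table} and \eqref{eq:fe}.

We choose the prime $\lambda_n\mid\ell_n$ of $\QQ(i)$ by
\[ \lambda_3=\lambda_5=(11),\qquad\lambda_4=(13,i-5). \]

\begin{prop}\label{prop:ord}
The representation $\rho_{n,\lambda_n}|_{G_K}$ is ordinary at every place $w\mid\ell_n$. More precisely, let $h_1<\dots<h_n$ be the Hodge--Tate weights, and let $v$ be the place of $F$ below $w$. The roots of $P_{n,v}$ are $u_m\ell_n^{h_m}$, with $\lambda_n$-adic units $u_m$. The restriction to $G_{K_w}$ is triangular with diagonal characters $\psi_m\eps^{-h_m}$, where $\psi_m$ is unramified and $\psi_m(\Frob_w)=u_m^{[K_w:F_v]}$.
\end{prop}

\begin{proof}
At $\fp$, modulo $11$, we have
\begin{equation}\label{eq:units}
c_1\equiv5+9i\quad(n=3),\qquad c_1\equiv2i,\quad c_2/11\equiv-3i\quad(n=5).
\end{equation}
At $\fq$, for $n=4$, we have $c_1\equiv1+6i$ and $c_2/13\equiv5$ modulo $13$. All these numbers are units at every prime of $\QQ(i)$ above $\ell_n$. By \eqref{eq:fe} and \eqref{eq:det}, the Newton slopes are then $h_1,\dots,h_n$. By \eqref{eq:sigma}, the polynomial at the conjugate place of $F$ is the complex conjugate one, and has the same slopes.

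Finally, in a weakly admissible module whose Newton and Hodge polygons agree, the sums of the eigenspaces of lowest slopes are weakly admissible submodules. They give the asserted filtration.
\end{proof}

\subsection{Residual images}
Let $\ol r_n$ be the semisimplified reduction of $r_{n,\lambda_n}$, and let $\Gamma_n$ be its image. We write $\GU_n(11)$ and $\SU_n(11)$ for the unitary groups inside $\GL_n(\FF_{121})$.

\begin{prop}\label{prop:image}
The groups $\Gamma_3$, $\Gamma_4$ and $\Gamma_5$ contain $\SU_3(11)$, $\SL_4(\FF_{13})$ and $\SU_5(11)$, respectively. Moreover, $\Gamma_n\subset\GU_n(11)$ for $n=3,5$.
\end{prop}

We do not compute the ramification at $2$ and $3$. The next lemma makes this unnecessary.

\begin{lem}\label{lem:CFT}
Let $\eta$ be a character of $G_F$ of finite order.
\begin{enumerate}
\item If $\eta$ is unramified outside $66$ and has order prime to $22$, then $\eta^\sigma=\eta$. If in addition its order is a power of $5$, it factors through $\Gal(F(\zeta_{11})/F)$.
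\item If $\eta$ has order $3$, is unramified outside $78$, and $\eta^\sigma=\eta^{-1}$, then $\eta(\Frob_\fp)\ne1$.
\item If $\eta^4=1$, $\eta$ is unramified outside $6$, and $\eta^\sigma=\eta^{-1}$, then $\eta^2(\Frob_\fp)=\eta^2(\Frob_\fq)$.
\end{enumerate}
\end{lem}

\begin{proof}
The field $F$ has class number one and fundamental unit $\epsilon_0=2+\sqrt3$. So characters of $G_F$ of odd order correspond to characters of odd order of $\prod_v\mathcal O_v^\times$ that are trivial on $\epsilon_0$.

The unit group at $2$ is a pro-$2$ group. Since $\zeta_3\notin\QQ_3(\sqrt3)$, the unit group at $3$ is $\{\pm1\}\times\ZZ_3^2$, and $\sigma$ acts on $\ZZ_3^2$ with eigenvalues $1$ and $-1$. Its characters of order $3$ that are inverted by $\sigma$ therefore factor through
\[ s(a+b\sqrt3)=b/a\in\ZZ/3. \]
As $s(\epsilon_0)\ne0$, no character of $G_F$ of order $3$ is both unramified outside $6$ and inverted by $\sigma$.

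(1) Only the $3$-primary and $5$-primary parts of $\eta$ can be nontrivial. The first is unramified at $11$, so its quotient by its conjugate is trivial by the preceding paragraph. The second is a character of $(\mathcal O_F/11)^\times\simeq\FF_{11}^\times\times\FF_{11}^\times$ that is trivial on $\epsilon_0$. Since $\epsilon_0\equiv8\bmod\fp$ generates $\FF_{11}^\times$, there are five such characters of $5$-power order. They are those of $\Gal(F(\zeta_{11})/F)$.

(2) The character $\eta$ must ramify at $13$. Its component there is a character of order $3$ of $\FF_{13}^\times$ evaluated at $x/\sigma(x)\bmod\fq$. For the generator $x=4+3\sqrt3$ of $\fp$, we have $s(x)=0$ and $x/\sigma(x)\equiv6\bmod\fq$. As $6$ is not a cube modulo $13$, the claim follows.

(3) Suppose $\eta^2\ne1$. It is $\sigma$-invariant and trivial on complex conjugations. So it cuts out a real abelian field of degree $4$ over $\QQ$ that contains $F$ and is unramified outside $6$. The quadratic character of $F/\QQ$ is not a square, as one sees on inertia at $3$. Hence this field is biquadratic, and equals $F(\sqrt2)$. Both $\fp$ and $\fq$ are inert in it.
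\end{proof}

We now prove Proposition \ref{prop:image}, starting with some remarks for $n=3,5$. The residue field is $\FF_{121}=\FF_{11}(i)$, and its multiplicative group is generated by $\gamma=4+i$. Complex conjugation reduces to the $11$-th power map. So \eqref{eq:fe} and the Chebotarev theorem show that the Frobenius twist of $\ol r_n$ satisfies
\begin{equation}\label{eq:unitary}
\ol r_n^{(11)}\simeq\ol r_n^\vee .
\end{equation}

If a character $\eta$ is a constituent of $\ol r_n$ over $\ol\FF_{11}$, then so is $\eta^*=(\eta^\sigma)^{-1}$, by \eqref{eq:sigma}. By Lemma \ref{lem:CFT}(1), the order of $\eta\eta^*$ is a power of $2$. Thus
\begin{equation}\label{eq:15}
\eta(\Frob_\fq)=\gamma^m,\quad\eta^*(\Frob_\fq)=\gamma^{m'}
\quad\Longrightarrow\quad m+m'\equiv0\bmod15 .
\end{equation}

Once $\ol r_n$ is known to be absolutely irreducible, \eqref{eq:unitary} provides an invariant Hermitian form. By \eqref{eq:det}, we then have $\Gamma_n\subset\mu_4\times\SU_n(11)$, with $\ol r_n(\Frob_\fq)$ in the second factor. Since $\SU_n(11)$ is perfect, it then suffices to show that this element lies in no irreducible maximal subgroup of $\SU_n(11)$. We take the lists of maximal subgroups from \cite[Chapter 8]{BHR}.

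\subsubsection*{The case $n=3$}
The characteristic polynomial of $\ol r_3(\Frob_\fq)$ is
\[ X^3-(9+9i)X^2+(9-9i)X-1. \]
Its roots are
\[ \gamma=4+i,\qquad\gamma^{-11}=8+2i,\qquad\gamma^{10}=8+6i. \]
All three exponents are $1$ modulo $3$. So \eqref{eq:15} excludes a constituent of dimension one, and $\ol r_3$ is absolutely irreducible.

The element $\ol r_3(\Frob_\fq)$ has order $40$ modulo scalars. An irreducible maximal subgroup of $\SU_3(11)$ of order divisible by $5$ has projective image $\mathrm{PGL}_2(\FF_{11})$ or $A_6$. Neither group has an element of order $40$.

\subsubsection*{The case $n=4$}
The characteristic polynomial of $\ol r_4(\Frob_\fp)$ over $\FF_{13}$ is
\[ X^4-6X^3+5X^2-4X+1=(X-8)(X^3+2X^2+8X+8), \]
and the cubic factor is irreducible. Suppose that $\ol r_4$ is reducible over $\FF_{13}$. It then has a unique constituent $\eta$ of dimension one, and $\eta(\Frob_\fp)=8$. By uniqueness and \eqref{eq:sigma}, $\eta^\sigma=\eta^{-1}$. By Proposition \ref{prop:ord}, the restriction of $\eta$ to inertia at $\fq$ is $\ol\eps^{\pm1}$ or $\ol\eps^{\pm2}$. So $\eta^4$ has order $3$. But $\eta^4(\Frob_\fp)=8^4=1$, contrary to Lemma \ref{lem:CFT}(2). Hence $\ol r_4$ is irreducible over $\FF_{13}$.

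We have $13^3-1=36\cdot61$, and a root of the cubic factor does not have its cube in $\FF_{13}$. So $\Gamma_4$ contains an element of order $61$. The elements of this order generate a normal subgroup $N$ of $\Gamma_4$, contained in $\SL_4(\FF_{13})$. By Clifford's theorem, the constituents of $N$ on $\FF_{13}^4$ have equal dimensions. One of them has dimension at least $3$, so $N$ is irreducible. No irreducible maximal subgroup of $\SL_4(\FF_{13})$ has order divisible by $61$. Therefore $N=\SL_4(\FF_{13})$.

\subsubsection*{The case $n=5$}
The characteristic polynomial of $\ol r_5(\Frob_\fq)$ is
\[ X^5-(5+7i)X^4+(3-i)X^3-(3+i)X^2+(5-7i)X-1. \]
Its roots are
\begin{equation}\label{eq:roots}
\gamma^{11}=4-i,\qquad\gamma^{-1}=8+9i,\qquad\gamma^{70}=3+5i,\qquad
\gamma^{20}=6+8i\ \ (\text{twice}).
\end{equation}
By Proposition \ref{prop:ord}, the inertial characters at either place above $11$ are
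\begin{equation}\label{eq:inertia}
\ol\eps^{\,3},\quad\ol\eps^{\,2},\quad1,\quad\ol\eps^{\,-2},\quad\ol\eps^{\,-3}.
\end{equation}
They are distinct, as $\ol\eps$ has order $10$.

Suppose there is a constituent $\eta$ of dimension one. By \eqref{eq:15}, the values of $\eta$ and $\eta^*$ at $\Frob_\fq$ are $\gamma^{70}$ and $\gamma^{20}$ in some order. In particular, $\eta\ne\eta^*$. Both values have order prime to $5$, and $\Frob_\fq$ generates $\Gal(F(\zeta_{11})/F)$. So both characters have order prime to $5$, by Lemma \ref{lem:CFT}(1). But only one of the characters \eqref{eq:inertia} has order prime to $5$, a contradiction.

Suppose next that the constituents have dimensions two and three. Let $W$ be the smaller one, and put $\eta=\det W$. By \eqref{eq:sigma} and \eqref{eq:unitary}, we have $W^\sigma\simeq W^\vee\simeq W^{(11)}$. Hence $\eta^\sigma=\eta^{-1}$ and $\eta^{12}=1$, so $\eta^4=1$ by Lemma \ref{lem:CFT}(1). The only product of two of the roots \eqref{eq:roots} that lies in $\mu_4$ is $\gamma^{90}$. It follows that
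\[ \eta^2(\Frob_\fq)=-1. \]
At each place above $11$, the pair of inertial characters of $W$ is stable under inversion. So it consists of the first and fifth, or the second and fourth, of \eqref{eq:inertia}. Thus $\eta$ is unramified outside $6$. In the notation of Proposition \ref{prop:ord} with $v=\fp$, the value $\eta^2(\Frob_\fp)=\eta(\Frob_w)$ is the reduction of $(u_1u_5)^2$ or of $(u_2u_4)^2$. Modulo $11$, \eqref{eq:units} gives $u_1\equiv2i$ and $u_2\equiv4$, while \eqref{eq:fe} gives $u_{6-m}\equiv u_m^{-11}$. So $u_1u_5\equiv-1$ and $u_2u_4\equiv1$. In both cases $\eta^2(\Frob_\fp)=1$, contrary to Lemma \ref{lem:CFT}(3).

Thus $\ol r_5$ is absolutely irreducible. The irreducible maximal subgroups of $\SU_5(11)$ are
\[ \mu_{12}^4\rtimes S_5,\qquad(\ZZ/13421)\rtimes(\ZZ/5),\qquad
\mathrm{PSU}_4(2),\qquad\mathrm{SO}_5(\FF_{11}). \]
The order of $\ol r_5(\Frob_\fq)$ is divisible by $120$, which excludes the second and third. In the first group, an element of order divisible by $5$ permutes the five coordinate lines cyclically and has trace zero, whereas our trace is $5+7i$. The last group is excluded because the roots \eqref{eq:roots} are not stable under inversion. This completes the proof of Proposition \ref{prop:image}. \qed

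\begin{proof}[Proof of Theorem \ref{thm:GR}]
Only the Zariski density remains. Take first $\lambda=\lambda_n$. Since $\ell_n\nmid n$, Proposition \ref{prop:image} shows that the trace zero adjoint representation $\ad^0\ol r_n$ is absolutely irreducible. Hence so is $\ad^0\rho_{n,\lambda_n}$. The Lie algebra of the Zariski closure of the image therefore either consists of scalars or contains $\mathfrak{sl}_n$. In the first case the projective image is finite, which is impossible because the Hodge--Tate weights are distinct. The determinant has infinite order, so the closure is $\GL_n$. The same then holds on every open subgroup of $G_F$.

Now let $\lambda$ be arbitrary. Suppose that, over $\ol\QQ_\ell$ and on some open subgroup, $\rho_{n,\lambda}$ has a subrepresentation of dimension $0<m<n$. Its determinant is de Rham, so it comes from an algebraic Hecke character. Let $\psi$ be a $\lambda_n$-adic realization of that character. For almost all $v$, the value $\psi(\Frob_v)$ is an eigenvalue of $\bigwedge^m\rho_{n,\lambda_n}(\Frob_v)$. This closed condition then holds on the Zariski closure of the image of $\rho_{n,\lambda_n}\oplus\psi$, which contains $\SL_n\times\{1\}$. But a general element of $\SL_n$ does not have the eigenvalue $1$ on $\bigwedge^m$. So the identity component $H$ of the Zariski closure of the image of $\rho_{n,\lambda}$ is irreducible, and in particular reductive.

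By the case of $\lambda_n$, the Frobenius polynomials over any finite extension of $F$ are Zariski dense among the monic polynomials of degree $n$. Hence $H$ has rank $n$. A connected reductive subgroup of $\GL_n$ of rank $n$ is a Levi subgroup, so $H=\GL_n$.
\end{proof}

\subsection{Automorphy}
We recall two definitions from \cite{ACC}. A finite irreducible subgroup $H\subset\GL_n(\ol\FF_\ell)$ is \textit{enormous} if the following three conditions hold:
\begin{itemize}
\item $H$ has no nontrivial quotient of $\ell$-power order;
\item $\coH^0(H,\ad^0)=\coH^1(H,\ad^0)=0$;
\item every simple submodule of $\ad^0$ has a nonzero vector fixed by a regular semisimple element of $H$.
\end{itemize}
A representation $\ol\rho$ of $G_K$ over $\ol\FF_\ell$ is \textit{decomposed generic} if there is a prime $p\ne\ell$, split completely in $K$, such that at each $w\mid p$ the representation is unramified and no ratio of two eigenvalues of $\Frob_w$ equals $p$.

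\begin{thm}[{Qian \cite[Thm.\,1.4]{Qian}}]\label{thm:Qian}
Let $K$ be an imaginary CM field, let $\ell>n$ be a prime, and let $\rho\colon G_K\to\GL_n(\ol\QQ_\ell)$ be continuous and unramified almost everywhere. Assume the following.
\begin{enumerate}
\item At each place above $\ell$, $\rho$ is potentially semistable and ordinary with regular Hodge--Tate weights.
\item $\ol\rho$ is absolutely irreducible and decomposed generic, and $\ol\rho(G_{K(\zeta_\ell)})$ is enormous.
\item $\ol\rho(g)$ is scalar for some $g\in G_K\setminus G_{K(\zeta_\ell)}$.
\end{enumerate}
Then there is a finite Galois CM extension $K'/K$ such that $\rho|_{G_{K'}}\simeq r_\iota(\Pi)$ for a regular algebraic cuspidal automorphic representation $\Pi$ of $\GL_n(\mathbb A_{K'})$.
\end{thm}

\begin{lem}\label{lem:enormous}
The group $H=\ol r_n(G_{K(\zeta_{\ell_n})})$ is enormous.
\end{lem}

\begin{proof}
Let $S$ be the perfect subgroup of $\Gamma_n$ given by Proposition \ref{prop:image}. Since $K(\zeta_{\ell_n})/F$ is abelian, $H$ contains $S$, with index prime to $\ell_n$. The module $\ad^0$ is simple and nontrivial for $S$, and any regular semisimple element of $S$ has nonzero fixed vectors in it. It remains to prove that $\coH^1(S,\ad^0)=0$.

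By \cite{GHTT}, this vanishing holds for every finite irreducible subgroup of $\GL_n(\ol\FF_\ell)$ when $\ell\ge2(n+1)$. That covers $n=3,4$.

For $n=5$, we may replace $S$ by $G=\GU_5(11)=\mu_{12}\times S$, and $\ad^0$ by the module $A$ of all $5\times5$ matrices. Fix an orthonormal basis. Let $N\subset G$ be the monomial subgroup, and put $L=\GU_2(11)\times\mu_{12}^3$.

These two subgroups generate $G$. Indeed, if a vector of norm one has at least two nonzero coordinates, then two of them have norms with nonzero sum. An $N$-conjugate of $L$ can make one of the two vanish. So $\langle N,L\rangle$ is transitive on vectors of norm one, and we conclude by induction on the dimension.

The centre of $L$ has order prime to $11$. Its fixed space in $A$ is the sum of the $2\times2$ block and three trivial modules. By the quoted result for $n=2$, we get $\coH^1(L,A)=0$. Now let $c\colon G\to A$ be a cocycle. As $11\nmid|N|$, we may assume that $c|_N=0$. The restriction $c|_L$ is the coboundary of a matrix $a$ fixed by $N\cap L$. Such a matrix is diagonal with $a_{11}=a_{22}$, so it is fixed by $L$. Hence $c|_L=0$, and $c=0$.
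\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AF}]
We apply Theorem \ref{thm:Qian} to $\rho=\rho_{n,\lambda_n}|_{G_K}$, with $K=\QQ(\zeta_{12})$ and $\ell=\ell_n$. Condition (1) is Proposition \ref{prop:ord}. The reduction $\ol\rho$ is a twist of $\ol r_n|_{G_K}$ by a power of $\ol\eps$. So it is absolutely irreducible, and $\ol\rho(G_{K(\zeta_\ell)})$ is enormous by Lemma \ref{lem:enormous}.

Let $K_1/K$ be the extension cut out by $\ad\ol\rho$. By \eqref{eq:sigma}, it is Galois over $\QQ$. By Proposition \ref{prop:image}, $\Gal(K_1/K)$ has a nonabelian simple normal subgroup of index at most $4$. Since $[K(\zeta_\ell):K]=\ell-1\ge10$, it follows that $\zeta_\ell\notin K_1$. This gives (3). It also gives infinitely many primes $p\not\equiv1\bmod\ell$ that split completely in $K_1$. Frobenius is scalar at every place above such a prime, so $\ol\rho$ is decomposed generic.

We obtain $K'$ and $\Pi$. The Hodge--Tate weights of $r_\iota(\Pi)$ are the numbers $\mu_m+n-m$, where $\mu$ is the weight of $\Pi$ (\cite{AHTW}; in the ordinary case see also \cite[Thm.\,6.1.2]{ACC}). So $\mu$ is as in \eqref{eq:weights}.

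Let $F'$ be the maximal totally real subfield of $K'$. It is Galois over $F$, because complex conjugation commutes with all automorphisms of $K'$. The representation $r_\iota(\Pi)$ extends to $G_{F'}$. By strong multiplicity one, $\Pi$ is therefore invariant under $\Gal(K'/F')$. By \cite[Ch.\,3, Thm.\,4.2]{AC}, it is the base change of a cuspidal representation $\pi$ of $\GL_n(\mathbb A_{F'})$, which is regular algebraic of weight $\mu$.

The representations $r_\iota(\pi)$ and $\rho_{n,\lambda_n}|_{G_{F'}}$ have the same irreducible restriction to $G_{K'}$. So they become isomorphic after twisting $\pi$ by the quadratic character of $K'/F'$, if necessary. Comparing Frobenius polynomials identifies the other Galois representations of $\pi$ with the other members of the system. Full monodromy follows from Theorem \ref{thm:GR}.
\end{proof}

\begin{cor}
For $n=3,4,5$, the Euler product
\[ \prod_{v\nmid6}\det\big(1-\Frob_v\,\mathrm N(v)^{-s}\mid M_{n,\lambda}\big)^{-1}, \]
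where $\lambda$ is taken prime to $v$ in each factor, extends meromorphically to $\CC$.
\end{cor}

\begin{proof}
The representation remains irreducible over $F'$. Repeating the cyclic descent above, we see that it is automorphic over every intermediate field $F''$ with $\Gal(F'/F'')$ solvable. Brauer's induction theorem then writes the Euler product as a product of integral powers of partial $L$-functions of cusp forms twisted by Hecke characters.
\end{proof}

\appendix
\section{Numerical data}\label{sect:tables}

\subsection{Point counts}
The following are the values of the finite sum \eqref{eq:a}. Over $\FF_{11}$, with $\sqrt3=6$:
\[
\begin{array}{c|rrrrrrrrrr}
t&0&2&3&4&5&6&7&8&9&10\\\hline
a_t&0&4&5&2&3&-2&-4&-1&6&-3\\
\chi(t)&1&i&-i&i&-1&-i&i&-i&-1&1
\end{array}
\]
Over $\FF_{13}$, with $\sqrt3=9$:
\[
\begin{array}{c|rrrrrrrrrr}
t&0&2&4&5&6&7&8&10&11&12\\\hline
a_t&-5&0&-6&0&0&3&3&-6&3&-6\\
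\chi(t)&1&i&i&i&-1&-i&-i&-i&-1&1
\end{array}
\]

Over $\FF_{p^2}$, the trace is unchanged under $t\mapsto\omega t$ and $t\mapsto t^p$. For $t\in\FF_p$, it equals $a^2-2p$, where $a$ is the trace over $\FF_p$. We list one element from each remaining orbit. For $\FF_{121}=\FF_{11}(\theta)$ there are $15$ orbits:
\begin{gather*}
\begin{array}{c|cccccccc}
t&4+\theta&4+8\theta&8+3\theta&8+10\theta&4\theta&7+5\theta&10+10\theta&8+6\theta\\\hline
a_t&-3&-12&-5&6&9&4&-3&-14
\end{array}\\[4pt]
\begin{array}{c|ccccccc}
t&2+6\theta&2+4\theta&4+5\theta&2\theta&5+5\theta&1+3\theta&2+8\theta\\\hline
a_t&-15&15&12&18&-18&-6&-6
\end{array}
\end{gather*}
For $\FF_{169}$ there are $26$ orbits. We take $t$ to be a root of $X^2-bX+c$, and list the pairs $(c,a_t)$:
\[
\begin{array}{c|llllll}
b=0&(2,-6)&(7,6)\\
b=1&(2,-18)&(3,1)&(4,-12)&(5,-15)&(8,6)&(12,-21)\\
b=2&(3,-15)&(6,24)&(7,3)&(8,8)&(9,-9)&(12,-3)\\
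b=4&(2,-18)&(6,-19)&(9,-8)&(10,9)&(11,15)&(12,-18)\\
b=8&(1,6)&(5,-6)&(8,12)&(9,10)&(10,6)&(11,-6)
\end{array}
\]

\subsection{Frobenius traces}
For $q=13,121,169$, we have $b(1)=6,-22,10$, respectively, and \eqref{eq:B} gives
\[ B_n(13)=(-1)^e\,i\,S_k(6),\qquad B_n(121)=S_k(22),\qquad B_n(169)=-S_k(10). \]
Since $S_k$ is odd, we can collect terms and write
\[ \tm_n(q)+B_n(q)=\sum_{a>0}w_e(a)S_k(a), \]
with coefficients $w_e(a)$ independent of $k$. Those not shown below are zero.
\[
\begin{array}[t]{c|cc}
\multicolumn{3}{c}{q=11}\\
a&w_0&w_1\\\hline
1&i&-i\\
2&2i&2i\\
3&-2&-2\\
4&0&2i\\
5&-i&i\\
6&-1&1\\
\multicolumn{3}{c}{}\\
\multicolumn{3}{c}{q=13}\\
a&w_0&w_1\\\hline
3&-1-2i&-1+2i\\
5&-1&-1\\
6&-1+i&1-i
\end{array}
\qquad
\begin{array}[t]{c|cc}
\multicolumn{3}{c}{q=121}\\
a&w_0&w_1\\\hline
3&-1+6i&-1-6i\\
4&-2&2\\
5&2&2\\
6&4+8i&-4-8i\\
9&-2+4i&-2-4i\\
13&-2&-2\\
14&-7&5\\
15&-4-4i&-4+4i\\
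18&2&2\\
21&1-2i&1+2i
\end{array}
\qquad
\begin{array}[t]{c|cc}
\multicolumn{3}{c}{q=169}\\
a&w_0&w_1\\\hline
1&-3&-3\\
3&4+4i&4-4i\\
6&-2-12i&-2-4i\\
8&-8&8\\
10&-4&0\\
12&-4-4i&4-4i\\
15&2-4i&2+4i\\
17&1&1\\
18&-2+4i&6-4i\\
19&2&2\\
21&-2&-2\\
24&-2+4i&2+4i\\
26&1&1
\end{array}
\]
Formula \eqref{eq:trace} now gives the traces used in Proposition \ref{prop:table}:
\[
\begin{array}{c|cccc}
q&\tau_1(q)&\tau_3(q)&\tau_4(q)&\tau_5(q)\\\hline
11&11&5+108i&-162+84i&737-1692i\\
121&121&-12849+27216i&-11392-27216i&-2947927-2266704i\\
13&13&3-162i&-116+162i&-895+1134i\\
169&169&-27249-55728i&15136-37584i&3915257+2388528i
\end{array}
\]
The theory imposes several relations on these numbers, all of which hold and serve as checks. One has $\tau_1(p^2)=\tau_1(p)^2$. For $n=3$, one has $|c_2|=p^2|c_1|$. For $n=4$, the ratio $c_2/\ol c_2$ lies in $\mu_4$. For $n=4,5$, the coefficient $c_2$ is divisible by $p$, as the Hodge numbers require.

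\end{document}
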